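\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\hbar}
\newcommand{\ot}{\otimes}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathbf A}
\newcommand{\WW}{\mathbf W}
\newcommand{\jj}{\mathbf j}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\DS}{\operatorname{DS}}

\begin{document}

\title[Drinfeld--Sokolov reduction for deformed conformal blocks]
{Drinfeld--Sokolov reduction for deformed conformal blocks and the quantum
Knizhnik--Zamolodchikov equations.\\ The case of an arbitrary simple Lie algebra}
\author{Claude}
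\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the screened conformal blocks of the deformed $\mathcal W$--algebra
$\mathcal W_{q,t}(\g)$ with the solutions of quantum Knizhnik--Zamolodchikov (qKZ)
equations, for every simple Lie algebra $\g$ and for simple finite-dimensional modules
of any highest weight. One family of screening currents gives the qKZ equations of the
quantum affine algebra of $\g$. The Langlands dual family gives those of a simply-laced
algebra, twisted by a diagram automorphism. In both cases we construct a complete system
of solutions by Jackson integrals. A solution is reduced to a block by means of a Coxeter
element. Such a correspondence was known for simply-laced $\g$ and fundamental modules.
\end{abstract}

\maketitle

\section{Introduction}

The Knizhnik--Zamolodchikov equations of a simple Lie algebra $\g$ are solved by
hypergeometric integrals \cite{SV}. Up to a rational factor, the integrand is a
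correlator of screening currents of the $\mathcal W$--algebra of $\g$. Thus one family of
integrals describes the conformal blocks of two different algebras. The reason is the
Drinfeld--Sokolov reduction \cite{DS}, whose quantization \cite{FF} turns the affine
algebra into the $\mathcal W$--algebra.

All these objects have difference analogues. Frenkel, Reshetikhin and Semenov-Tian-Shansky
\cite{FRS} introduced the reduction of difference operators and carried it out for
$SL_2$. It was extended to all groups in \cite{SS}, where the constraint is given by a
Coxeter element, and a quantum version was proposed in \cite{Se}. Its Miura transformation
has recently been identified with the $q$--character map \cite{FL,Z1}. The algebra
$\mathcal W_{q,t}(\g)$ was defined in \cite{FR} by two families of screening currents,
$S_i^-$ and $S_i^+$. The conformal blocks of a quantum affine algebra satisfy the qKZ
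equations \cite{IFR}. One would like to know whether the reduction still matches the
blocks on the two sides.

Integral solutions of the qKZ equations in type $A$ were found in \cite{Re,Ma,TV1}, and
their completeness for $\mathfrak{sl}_2$ was proved in \cite{TV2}. Aganagic, Frenkel and
Okounkov \cite{AFO} related qKZ solutions to the blocks of $\mathcal W_{q,t}(\g)$ and
called this the quantum $q$--Langlands correspondence. They proved it for simply-laced
$\g$ and fundamental modules, using quasimaps to Nakajima varieties (see also \cite{AO}).
For the other Lie algebras the correspondence remained conjectural, and even the right
equations were in doubt; see \cite{FKSZ} and \cite{FHR}, where ``folded'' qKZ equations
are predicted.

In this paper we establish the correspondence for all $\g$ and for both families of
screening currents. We place simple finite-dimensional modules at generic points and fix
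a nonresonant twist. Theorem~\ref{t1} says that Jackson integrals of the screened
correlators, with a weight function inserted, solve the qKZ equations and span the space
of solutions. Theorem~\ref{t2} gives an isomorphism from this space onto the space of
screened blocks, regarded as operators between Fock modules. The vacuum matrix element of
a block is the value of the corresponding solution on one vector, which does not depend on
the marked points.

The currents $S_i^-$ lead to the ordinary qKZ equations of $\g$. The currents $S_i^+$ lead
to the equations of the simply-laced algebra that folds to the Langlands dual ${}^L\g$, in
which each shift is accompanied by the diagram automorphism. The idea of combining these
two operations appears in the string-theoretic discussion of \cite{AFO}, and for opers in
\cite{Z2}.

The difficulty is that in general type there are no explicit $R$--matrices, the poles of
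the integrand collide, and the geometry used in \cite{AFO} is not available. We compare
both sides with a third space, that of twisted traces on a bimodule over the negative half
of the quantum loop algebra. The qKZ equations then express the cyclicity of a trace.
Several ingredients have predecessors. Weight functions of general type, with their
coideal and multiplicativity properties, go back to \cite{EKP}. Quotients of shuffle
bimodules by twisted commutators were used for toroidal $\mathfrak{gl}_1$ in \cite{FJMM}.
Lemma~\ref{res} is a form of the residue description of simple modules in \cite{Ne}. We
include proofs of the versions that we need.

As in \cite{AFO}, blocks are defined by free field integrals. The parameters in \cite{AFO}
differ from ours by a shift of the quantum parameter by a power of the step. We do not
compute the periodic matrix relating our solutions to the basis given by intertwining
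operators, which \cite{AFO} express through elliptic stable envelopes in their setting.

Sect.~2 fixes the notation on both sides. Sect.~3 constructs the weight functions. In
Sect.~4 we prove two uniqueness statements for twisted traces. Sect.~5 solves the qKZ
equations, and Sect.~6 carries out the reduction to $\mathcal W$--algebra blocks.

\section{Preliminaries}

\subsection{Screening currents and vertex operators}
We follow \cite{FR}. Let $I$ be the set of nodes of $\g$ and $(C_{ij})$ its Cartan matrix.
Write $(\alpha_i,\alpha_j)=r_iC_{ij}$, with $r_i=1$ for short roots. Fix logarithms of
$q,t\in\C^\times$ and put $\beta=\log t/\log q$, $q_i=q^{r_i}$,
$$C_{ij}(q,t)=(q_it^{-1}+q_i^{-1}t)\delta_{ij}-[2\delta_{ij}-C_{ij}]_q .$$
We assume that $q,t$ are multiplicatively independent and that $C(q^n,t^n)$ is invertible
for $n\ne0$. The Heisenberg algebra has generators $y_i[n]$, or equivalently
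$a_j[n]=\sum_iC_{ij}(q^n,t^n)y_i[n]$, with
$$[a_i[n],y_j[m]]=\tfrac1n(q_i^n-q_i^{-n})(t^n-t^{-n})\,\delta_{ij}\delta_{n,-m}.$$
On the Fock module $\pi_\nu$ we have $a_i[0]=(\nu,\alpha_i)$. Let
$e^\mu:\pi_\nu\to\pi_{\nu+\mu}$ be the shift operator. With sums over $n\neq0$, set
\begin{align*}
S_i^-(z)&=e^{\alpha_i}z^{a_i[0]/\beta}
 :\!\exp\sum\frac{-a_i[n]z^{-n}}{t^n-t^{-n}}\!:\,,\\
V_i^-(z)&=e^{-\omega_i}:\!\exp\sum\frac{y_i[n]z^{-n}}{t^n-t^{-n}}\!:\,,\\
S_i^+(z)&=e^{-\beta\alpha_i/r_i}z^{-a_i[0]/r_i}
 :\!\exp\sum\frac{a_i[n]z^{-n}}{q_i^n-q_i^{-n}}\!:\,,\\
V_i^+(z)&=e^{\beta\omega_i/r_i}:\!\exp\sum\frac{-y_i[n]z^{-n}}{q_i^n-q_i^{-n}}\!:\,.
\end{align*}
The algebra $\mathcal W_{q,t}(\g)$ is the commutant of the integrals of the $S_i^\pm$. The
$V_i^\pm$ are its fundamental vertex operators, up to a power of $z$ that is a scalar on
$\pi_\nu$.

\subsection{The two cases}
To each sign we attach a Lie algebra $\fa$, a diagram automorphism $\sigma$ of $\fa$, a
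quantum parameter $\h$ and a step $p$.
\begin{itemize}
\item[$(-)$] $\fa=\g$, $\sigma=\mathrm{id}$, $\h=q^{-1}$, $p^{1/2}=t$.
\item[$(+)$] $\fa$ is simply-laced with $\fa^\sigma={}^L\g$, $\h=t^{-1}$, $p^{1/2}=q$. Here
$\fa=A_{2\ell-1},D_{\ell+1},E_6,D_4$ for $\g=B_\ell,C_\ell,F_4,G_2$. For simply-laced $\g$
we take $\fa=\g$ and $\sigma=\mathrm{id}$.
\end{itemize}
From now on we fix one case, omit the sign, and assume $|p|<1$. Let $J$ be the set of nodes
of $\fa$, $(B_{ij})$ its symmetrized Cartan matrix, and $r$ the order of $\sigma$. We
identify $I$ with a connected subdiagram of $J$ that meets each $\sigma$--orbit once.

Add a second copy $J'$ of $J$, with the same action of $\sigma$, and put
$$B_{ij'}=B_{j'i}=-\tfrac12B_{ii}\delta_{ij},\qquad B_{i'j'}=0 .$$
Elements of $J\sqcup J'$ are called colors. Let $\rho_i$ be the length of the orbit of $i$,
and let $\rho_{ij}=\min(\rho_i,\rho_j)$ and $p_{ij}=p^{\rho_{ij}}$. For $i\in I$ we have
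$\rho_i=1$ in case $(-)$ and $\rho_i=r_i$ in case $(+)$. For $i,j\in I\sqcup I'$,
\begin{equation}\label{fold}
B_{\sigma^ni,j}=B_{ij}\ \text{ if }\rho_{ij}\mid n,\qquad B_{\sigma^ni,j}=0\ \text{ otherwise}.
\end{equation}
For arbitrary colors define the symmetric, $\sigma$--invariant numbers
$$b_{ij}=\frac{\log\h}{r\log p}\sum_{n=1}^rB_{\sigma^ni,j}.$$

Write $(x;p)=\prod_{n\ge0}(1-xp^n)$ and $\xi=z'/z$. The identity
$\exp\sum_{n>0}x^n/(n(1-p^n))=(x;p)^{-1}$ shows that, in both cases, $S_i(z)S_j(z')$ is the
normally ordered product multiplied by
\begin{align}
&z^{-2b_{ii}}(1-\xi)\frac{(p_{ii}\h^{B_{ii}}\xi;p_{ii})}{(\h^{-B_{ii}}\xi;p_{ii})},
&&i=j,\label{ope1}\\
&z^{-2b_{ij}}\frac{(p_{ij}^{1/2}\h^{B_{ij}}\xi;p_{ij})}{(p_{ij}^{1/2}\h^{-B_{ij}}\xi;p_{ij})},
&&i\ne j.\label{ope2}
\end{align}
For $S_i(z)V_j(z')$ the factor is \eqref{ope2} with $j$ replaced by $j'$.

\subsection{The quantum loop algebra}
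Let $U=U_\h(L\fa)$, with Drinfeld generators $e_{j,n}$, $f_{j,n}$, $k_j^{\pm1}$, $H_{j,n}$
and triangular decomposition $U=U^-\ot U^0\ot U^+$ \cite{Be}. Put $\h_j=\h^{B_{jj}/2}$ and
$$\psi_j^\pm(z)=\sum_n\psi^\pm_{j,n}z^{-n}
=k_j^{\pm1}\exp\Big(\pm\sum_{n>0}H_{j,\pm n}z^{\mp n}\Big).$$
Our normalization is $k_if_{j,m}k_i^{-1}=\h^{-B_{ij}}f_{j,m}$ and
$$[H_{i,n},f_{j,m}]=-\frac{\h^{nB_{ij}}-\h^{-nB_{ij}}}{n}f_{j,m+n},\qquad
[e_{i,n},f_{j,m}]=\delta_{ij}\frac{\psi^+_{i,n+m}-\psi^-_{i,n+m}}{\h_i-\h_i^{-1}}.$$
On the Chevalley generators, indexed by $J\cup\{0\}$, the coproduct is
$\Delta e_j=e_j\ot1+k_j\ot e_j$ and $\Delta f_j=f_j\ot k_j^{-1}+1\ot f_j$. For $j\in J$ we
have $f_j=f_{j,0}$.

Let $\n^+$ and $\n^-$ be the spans of all $e_{j,n}$ and of all $f_{j,n}$. We use the
following estimates (\cite{Da}; see \cite[Theorem 2.6]{He}). Modulo $U\ot U\n^+$,
\begin{gather}
\Delta e_{j,n}\equiv e_{j,n}\ot1,\qquad \Delta H_{j,n}\equiv H_{j,n}\ot1+1\ot H_{j,n},
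\label{co1}\\
\Delta f_{j,n}\equiv1\ot f_{j,n}+\sum_{k=0}^{n-1}f_{j,n-k}\ot\psi^+_{j,k}\qquad(n>0).
\label{co2}
\end{gather}
The Cartan anti-involution turns the first formula of \eqref{co1} into
\begin{equation}\label{co3}
\Delta f_{j,n}\in1\ot f_{j,n}+\n^-U\ot U .
\end{equation}

A simple finite-dimensional module $W$ (of type 1) is determined by a finite multiset $\A$
of pairs $(j',a)\in J'\times\C^\times$, its \emph{Drinfeld roots} \cite{CP}. On its highest
vector $v$ the series $\psi_j^\pm(z)$ act by the expansions of
$$\psi_j(z)=\prod_{(j',a)\in\A}\frac{\h_jz-a}{z-\h_ja}.$$
If no root of $W_1$ is in the $\h^\Z$--orbit of a root of $W_2$, then $W_1\ot W_2$ is
simple, and its roots are those of $W_1$ and $W_2$ together (see \cite{FM,He}). There is
then a unique isomorphism $\check R:W_1\ot W_2\to W_2\ot W_1$ preserving the highest vector.

Put $\tau(j,x)=(\sigma j,px)$. Let $\tau^*$ be the Hopf automorphism of $U$ with
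$\tau^*f_{j,n}=p^nf_{\sigma^{-1}j,n}$ and $\tau^*e_{j,n}=p^ne_{\sigma^{-1}j,n}$. The
pull-back of $W$ by $\tau^*$ is denoted by $\tau W$. Its roots are $\tau\A$.

\subsection{The qKZ equations}
Fix simple modules $W_1,\dots,W_n$ such that the roots of $W_l$ lie in $a_l\h^\Z$, where
\begin{equation}\label{gen}
a_l/a_{l'}\notin\h^\Z p^\Z\qquad(l\ne l').
\end{equation}
Every simple module is a tensor product of modules with roots in a single orbit. The
module $\WW=W_1\ot\dots\ot W_n$ is simple. So is every module obtained from it by permuting
the factors and applying powers of $\tau$ to them; we call these the \emph{translates} of
$\WW$.

A vector whose weight lies $\sum m_j\alpha_j$ below the highest one has \emph{depth}
$d\in\Z_{\ge0}^I$, where $d_i$ is the sum of the $m_j$ over the orbit of $i$. Depth in
$U^-$ is defined in the same way. Let $\WW_d$ be the subspace of depth $d$.

Let $s\in\C^I$ and $u_i=p^{s_i}$, and extend both to $\sigma$--invariant functions on $J$.
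A \emph{solution of the qKZ equations} of depth $d$ assigns to each translate a linear
form $\Psi$ on its subspace of depth $d$, in such a way that
\begin{gather}
\Psi_{\dots W_{l+1},W_l\dots}\circ\check R=\Psi_{\dots W_l,W_{l+1}\dots},\label{kz1}\\
\Psi_{\tau W_1,W_2,\dots,W_n}(\eta_1\ot\dots\ot\eta_n)
=u^{\gamma}\,\Psi_{W_2,\dots,W_n,W_1}(\eta_2\ot\dots\ot\eta_n\ot\eta_1).\label{kz2}
\end{gather}
Here $\gamma$ is the depth of $\eta_1$, and the equations are imposed for all translates.
For $\sigma=\mathrm{id}$ they are the transposed equations of \cite{IFR}, with normalized
$R$--matrices, restricted to the lattice $a_l\mapsto p^{k_l}a_l$. The space of solutions is
denoted by $\Sol_d$. A solution is determined by its value on $\WW$, so
$\Sol_d\subset\WW_d^*$.

We call $u$ \emph{nonresonant} if $u^{r\gamma}\notin\h^\Z p^\Z$ for all
$\gamma\in\Z_{\geq0}^I$ with $0\ne\gamma\le d$.

\section{Weight functions}

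\subsection{The shuffle product}
A \emph{letter} is a pair $X=(j,x)\in J\times\C^\times$. Drinfeld roots are regarded as
\emph{frozen letters}. For $X=(i,x)$ and $Y=(j,y)$, frozen or not, put
$$\zeta(X,Y)=\frac{\h^{-B_{ij}}x-y}{x-y},$$
which is $1$ if $B_{ij}=0$. Then $\zeta(\tau X,\tau Y)=\zeta(X,Y)$, and for $X=(j,x)$
\begin{equation}\label{psi}
\psi_j(x)=\prod_{A\in\A}\zeta(X,A)/\zeta(A,X).
\end{equation}
Let $\F(\A)$ be the direct sum over $m\geq 0$ of the spaces of symmetric rational functions
of $m$ letters whose denominators are products of factors $x_k$, $x_k-x_l$ and $x_k-a$, with
$a$ a coordinate of a root in $\A$. For $F\in\F(\A')$ and $G\in\F(\A'')$ define
$F*G\in\F(\A'\sqcup\A'')$ by
$$(F*G)(X_1,\dots,X_m)=\sum_{P\sqcup Q=\{X_1,\dots,X_m\}}F(P)\,G(Q)
\prod_{X\in P\sqcup\A',\ Y\in Q\sqcup\A''}\zeta(X,Y).$$
This product is associative. Sending $f_{j,n}$ to the function $x^n$ of one letter of color
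$j$ defines a homomorphism $U^-\to\F(\varnothing)$ \cite{En,NT}. We denote an element of
$U^-$ and its image by the same symbol. Thus $\F(\A)$ is a $U^-$--bimodule, and
$\tau^*F=F\circ\tau$.

\begin{lem}\label{res}
Let $W$ be simple, $v^*$ the covector dual to $v$, and $F\in U^-$. Put $X_k=(j_k,x_k)$. Up
to a nonzero factor depending only on the $j_k$, the number
$\langle v^*,e_{j_1,n_1}\cdots e_{j_m,n_m}Fv\rangle$ equals
$$\sum_{x^0}\ \Res_{x_m=x_m^0}\cdots\Res_{x_1=x_1^0}
\frac{F(X_1,\dots,X_m)\prod_kx_k^{n_k}\psi_{j_k}(x_k)}{\prod_{k<l}\zeta(X_k,X_l)}
\prod_k\frac{dx_k}{x_k}.$$
The sum is finite, and each $x_k^0$ lies in the $\h^\Z$--orbit of a Drinfeld root.
\end{lem}

\begin{proof}
Let $Z=(j,z)$. Moving $\psi_j^\pm(z)$ to the right across a letter $Y$ produces the
expansion of $\zeta(Z,Y)/\zeta(Y,Z)$ at $z=\infty$ or $z=0$. Take for $F$ a product of $m$
generators and commute $e_{j,n}$ with each of them. We obtain $e_{j,n}Fv=F'v$, where
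$$F'(X_1,\dots,X_{m-1})=\frac1{\h_j-\h_j^{-1}}\oint
\frac{z^n\psi_j(z)F(X_1,\dots,X_{m-1},Z)}{\prod_k\zeta(X_k,Z)}\,\frac{dz}{2\pi iz}.$$
The contour is the boundary of an annulus containing all the poles in $\C^\times$.
Iteration gives an integral over the boundaries of $m$ annuli, each much wider than the
preceding one. Now evaluate it by residues in the order $x_1,\dots,x_m$.
\end{proof}

\subsection{A bimodule}
Regard $U^-$ as the $U$--module generated by a vector $1$ that is killed by $\n^+$, by the
$H_{j,n}$ and by the $k_j-1$.

\begin{lem}\label{coideal}
$\Delta(U^-)\subset U^-\ot U$.
\end{lem}

\begin{proof}
Let $\mathrm{pr}:U\to U/\n^-U\simeq U^0U^+$ be the projection, and let $U'$ be the set of
$y$ with $(\mathrm{pr}\ot\mathrm{id})\Delta y=1\ot y$. Coassociativity gives
$\Delta(U')\subset U'\ot U$, and \eqref{co3} gives $U^-\subset U'$. Conversely, write
$y\in U'$ as $\sum F_ay_a$, with linearly independent $F_a\in U^-$ and $y_a\in U^0U^+$.
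Apply the second factor of $(\mathrm{pr}\ot\mathrm{id})\Delta y$ to the vector $1$. By
\eqref{co3} and \eqref{co1} the result is $\sum y_a\ot F_a$. It also lies in $1\ot U^-$, so
all $y_a$ are scalars. Hence $U'=U^-$.
\end{proof}

For a simple module $W$ let $M(W)=U^-\ot W$ be the tensor product of $U$--modules. By
Lemma~\ref{coideal} the action of $U^-$ commutes with right multiplication on the first
factor. So $M(W)$ is a $U^-$--bimodule, and the counit axiom gives
\begin{equation}\label{counit}
F\cdot(1\ot\eta)\equiv1\ot F\eta\pmod{M(W)\cdot\n^-U^-}.
\end{equation}

This bimodule is generated by $1\ot v$. Indeed, the difference
$f_{j,n}\cdot(F\ot\eta)-F\ot f_{j,n}\eta$ involves only vectors of $W$ whose total depth
is at most that of $\eta$, and we can use induction on the total depth.

A \emph{word} is a sequence of colors in $J$ with a bar,
$\jj=(j_1\dots j_k\,|\,j_{k+1}\dots j_m)$. For $g=x_1^{n_1}\cdots x_m^{n_m}$ put
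$$[\jj,g]=f_{j_1,n_1}\cdots f_{j_k,n_k}\cdot(1\ot v)\cdot f_{j_{k+1},n_{k+1}}\cdots f_{j_m,n_m},$$
and extend linearly to Laurent polynomials $g$. The same formula with the constant
$1\in\F(\A)$ in place of $1\ot v$ defines $[\jj,g]\in\F(\A)$. In $\F(\A)$ we have
\begin{align}
[(\dots ij\dots),(x-\h^{-B_{ij}}y)g]&=[(\dots ji\dots),(\h^{-B_{ij}}x-y)g],\label{r1}\\
\Big[(\dots j|\dots),g\prod_{(j',a)\in\A}(x-\h_ja)\Big]
&=\Big[(\dots|j\dots),g\prod_{(j',a)\in\A}(\h_jx-a)\Big].\label{r2}
\end{align}
Here each variable moves together with its letter. In \eqref{r1} the variables $x,y$ belong
to the displayed $i,j$, and in \eqref{r2} the variable $x$ belongs to $j$. Moreover
$[\jj,hg]=h\,[\jj,g]$ in $\F(\A)$ if $h$ is \emph{symmetric}, that is, symmetric in the
variables of each color.

\begin{prop}\label{w}
There is a unique map of bimodules $w:M(W)\to\F(\A)$ with $w(1\ot v)=1$.
\end{prop}

\begin{proof}
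We must show that a relation $\sum_a[\jj_a,g_a]=0$ in $M(W)$, which we may take to be
homogeneous in weight, also holds in $\F(\A)$.

Since $\h$ is not a root of unity, the matrices $(\h^{nB_{ij}}-\h^{-nB_{ij}})_{i,j\in J}$
are invertible. So there are combinations $P_{j,n}$ of the $H_{i,n}$ with
$[P_{j,n},f_{i,m}]=\delta_{ij}f_{i,m+n}$. Subtract from $P_{j,n}$ its eigenvalue on $v$. By
\eqref{co1} it then acts on $[\jj,g]\in M(W)$ by multiplying $g$ by the $n$th power sum of
the variables of color $j$. Hence a relation in $M(W)$ remains true when all the $g_a$ are
multiplied by a symmetric Laurent polynomial.

Next we check \eqref{r2} in $M(W)$. It is enough to treat one letter, and by the preceding
paragraph we may take $g=x^n$ with $n>0$. Let $D(x)=x^n\prod(x-\h_ja)=\sum c_kx^k$. Then
$D\psi_j$ is a polynomial divisible by $x$. By Lemma~\ref{res} the vector
$\sum c_kf_{j,k}v$ is singular, hence zero. By \eqref{co2} the left side of \eqref{r2} is
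therefore $[(\,|j),D\psi_j]$, as required.

Now multiply the given relation by $h=\prod_k\prod_{(j_k',a)\in\A}(x_k-\h_{j_k}a)$. Using
\eqref{r2}, move all the letters to the right of the bar, one after another. The relation
becomes $F\ot v=0$ for some $F\in U^-$, so $F=0$. The same steps in $\F(\A)$ give
$h\sum_a[\jj_a,g_a]=1*F=0$, and we can cancel $h$.
\end{proof}

We write $w(\eta)=w(1\ot\eta)$ and call it the \emph{weight function} of $\eta\in W$.

\begin{prop}\label{wprop}
For every translate of $\WW$,
$$w(\eta_1\ot\dots\ot\eta_n)=w(\eta_n)*\dots*w(\eta_1),\qquad w(\check R\eta)=w(\eta).$$
Moreover $w_{\tau W}(\eta)\circ\tau=w_W(\eta)$ for every simple module $W$.
\end{prop}

\begin{proof}
The map $(1\ot\eta_2)\ot m\mapsto m\ot\eta_2$ identifies the bimodule
$M(W_2)\ot_{U^-}M(W_1)$ with $M(W_1\ot W_2)$. Hence $m_2\ot m_1\mapsto w(m_2)*w(m_1)$ is a
map of bimodules on $M(W_1\ot W_2)$. It sends the generator to $1$, so it equals $w$. The
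first formula follows by induction. Similarly, $\mathrm{id}\ot\check R$ is a map of
bimodules preserving the generator, which gives the second formula. Finally, the maps
$\tau^*\ot\mathrm{id}:M(\tau W)\to M(W)$ and $F\mapsto F\circ\tau$ preserve the generators,
and both twist the two actions of $U^-$ by $\tau^*$. This gives the third.
\end{proof}

\section{Twisted traces}

\subsection{Overview}
Let $\M=w(M(\WW))$, and let $\M_d$ be its part of depth $d$. It is spanned by the functions
$[\jj,g]$, where $\jj$ has $d_i$ colors in the orbit of $i$. For $F\in U^-$ of depth
$\gamma$ put $\vartheta(F)=u^\gamma\tau^*F$. A \emph{trace} is a linear form $T$ on $\M_d$
that vanishes on all the \emph{twisted commutators} $m*F-\vartheta(F)*m$ of depth $d$.

Choose an order on $I$, and hence a Coxeter element of the Weyl group of $\g$. Let $\jj_0$
be the word that lists the elements $i\in I$ in increasing order, each $d_i$ times, and
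ends with the bar. Let $\Lambda_d$ be the algebra of symmetric Laurent polynomials in $d_i$
variables of each color $i\in I$. On configurations with these colors put
\begin{equation}\label{Omega}
\Omega=\prod_{j_k<j_l}\zeta(X_k,X_l)\ \prod_k\prod_{A\in\A}\zeta(X_k,A),
\end{equation}
and put $\Omega=0$ on the other configurations. Shuffle products of letters of one color
are Laurent polynomials, and $f_{i,0}^{\,k}$ is the nonzero constant
$\prod_{l=1}^k(1-\h_i^{-2l})/(1-\h_i^{-2})$. Hence $[\jj_0,1]$ is a nonzero multiple of
$\Omega$, and the functions $[\jj_0,g]$ make up the space $\Omega\Lambda_d$.

The correspondence rests on three properties.
\begin{itemize}
\item[(i)] A trace is determined by its values on the weight functions.
\item[(ii)] A trace is determined by its values on $\Omega\Lambda_d$.
\item[(iii)] Jackson integrals are traces, they satisfy the qKZ equations, and they span a
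space of dimension $\dim\WW_d$.
\end{itemize}
We prove (i) and (ii) in this section and (iii) in the next one.

\subsection{Reduction to weight functions}

\begin{prop}\label{first}
For every $m\in\M_d$ there is a vector $\eta(u)\in\WW_d$, rational in $u$ and regular at
nonresonant $u$, such that $m-w(\eta(u))$ is a sum of twisted commutators. For
$m=[\jj_0,1]$ one can choose $\eta(u)$ independent of $a_1,\dots,a_n$ and of $p$.
\end{prop}

\begin{proof}
Let $\mathsf B^+$, resp.\ $\mathsf B^-$, be the Hopf subalgebra generated by the $k_j^{\pm1}$
and the Chevalley generators $e_j$, resp.\ $f_j$, for $j\in J\cup\{0\}$. Grade it by
\emph{height}, the number of Chevalley generators. The subalgebras
$N^\pm=U^-\cap\mathsf B^\pm$ are graded by weight and loop degree, hence by height. They
generate $U^-$, because $f_{j,n}\in N^+$ for $n>0$ and $f_{j,n}\in N^-$ for $n\le0$. By
Lemma~\ref{coideal}, $\Delta N^\pm\subset N^\pm\ot\mathsf B^\pm$.

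Call a homogeneous element $F\in N^\pm$ of height $\ell$ \emph{special} if
$$\Delta F\in F\ot k+N^\pm_{<\ell}\ot\mathsf B^\pm$$
for some monomial $k$ in the $k_j^{\pm1}$. For any homogeneous $F$, the component of
$\Delta F$ of heights $(\ell,0)$ has the form $\sum_kF_k\ot k$. The counit axiom gives
$F=\sum F_k$, and coassociativity shows that each $F_k$ is special. So the special elements
span $N^\pm$. Filter $U^-$ by the total height of products of special elements. The
automorphism $\vartheta$ preserves this filtration.

Define an operator on $M(\WW)$ by $\Theta(F\ot\eta)=\vartheta(F)\cdot(1\ot\eta)$. Since
$F\ot\eta=(1\ot\eta)\cdot F$, it is the identity modulo twisted commutators. Let $F$ be a
product of special elements of total height $\ell>0$. Its depth $\gamma$ is nonzero; let
$n$ be its loop degree. For a weight vector $\eta$, the element $\Theta(F\ot\eta)$ is a power
of $\h$ times $\vartheta(F)\ot\eta$, modulo lower filtration. Therefore
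$$\Theta^r(F\ot\eta)\in u^{r\gamma}p^{rn}\h^{n'}F\ot\eta+U^-_{<\ell}\ot\WW$$
for some integer $n'$. For nonresonant $u$ the coefficient is not $1$. So $F\ot\eta$ is
congruent to an element of lower filtration, with coefficients rational in $u$. By
induction we reach $1\ot\WW$, and it remains to apply $w$.

For $m=[\jj_0,1]$ the whole computation takes place in the subalgebra generated by the
$f_{j,0}$. It uses only the formula for $\Delta f_{j,0}$ and the structure of $\WW$ as a
$U_\h(\fa)$--module.
\end{proof}

\subsection{Reduction to the Coxeter word}

\begin{prop}\label{second}
A trace that vanishes on $\Omega\Lambda_d$ is zero.
\end{prop}

\begin{proof}
For each word $\jj$ take the largest ideal of Laurent polynomials on which the form
$g\mapsto T([\jj,g])$ vanishes. Regard each zero of this ideal as a sequence of letters
with a bar. Let $Z$ be the set of all sequences obtained in this way from all words. If
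$T\ne0$, then $Z$ is not empty, by the Nullstellensatz. By assumption $Z$ contains no
sequence with the word $\jj_0$.

Call two letters \emph{linked} if the ratio of their coordinates lies in $\h^\Z$. Call a
letter linked to the bar if it is linked to a Drinfeld root. The set $Z$ is stable under
two kinds of moves.
\begin{itemize}
\item[(a)] Exchange two neighbors, letters or the bar, that are not linked. This follows
from \eqref{r1} and \eqref{r2}, since the polynomial factors on both sides do not vanish
at such a point.
\item[(b)] Remove a letter $X$ from the left end and put $\tau X$ at the right end, or do
the reverse. This is the trace relation for $F=f_{j,n}$, $n\in\Z$.
\end{itemize}

Take a sequence in $Z$ and consider the letters whose coordinates lie in one coset
$x_0\h^\Z p^\Z$. A letter has \emph{level} $k$ if its coordinate lies in $x_0\h^\Z p^k$. If the
coset contains Drinfeld roots, we choose $x_0$ so that they all have level $0$, which is
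possible by \eqref{gen}. Otherwise we choose $x_0$ so that all the levels are positive.

Suppose that nothing linked to a letter $X$ stands to its left. By (a) we can bring $X$ to
the left end, and by (b) we can raise its level by one. This can be repeated as long as the
new level is unoccupied. The relative order of the other letters and the bar does not
change. We treat in this way all letters of positive level, and then the letters of level
$0$ to the left of the bar. We go through the levels from the top down, and through each
level from left to right. Each letter is sent to a high level, lower than those already
used, at which its color lies in $I$. Symmetrically, we send the letters of negative level
and the letters of level $0$ to the right of the bar to distinct low levels, again with
colors in $I$.

After doing this for every coset we have a sequence in $Z$ with no links and with all
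colors in $I$. By (a) it can be rearranged so that its word is $\jj_0$. Hence $Z$ is empty
and $T=0$.
\end{proof}

\section{Solutions of the qKZ equations}

\subsection{The integrand}
For $X=(i,x)$ and $Y=(j,y)$, frozen or not, put $\xi=x/y$ and
\begin{equation}\label{K}
K(X,Y)=\h^{\epsilon_{ij}}\,\xi^{\,b_{ij}}\,\zeta(X,Y)^{-1}\prod_{n\ge1}
\frac{1-\h^{B_{\sigma^ni,j}}p^n\xi}{1-\h^{-B_{\sigma^ni,j}}p^n\xi},
\end{equation}
where $\epsilon_{ij}=\frac1r\sum_{n=1}^rnB_{\sigma^ni,j}$. Coordinates are taken together
with their logarithms, and $\tau$ adds $\log p$ to the logarithm. The constants are chosen
so that $\h^{\epsilon_{\sigma i,j}-\epsilon_{ij}}p^{b_{ij}}=\h^{B_{\sigma i,j}}$. It follows
that
\begin{equation}\label{Keq}
\begin{gathered}
K(\tau X,\tau Y)=K(X,Y),\\
K(\tau X,Y)\zeta(Y,\tau X)=K(X,Y)\zeta(X,Y),\\
K(Y,\tau X)\zeta(Y,\tau X)=K(Y,X)\zeta(X,Y).
\end{gathered}
\end{equation}
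The first two identities are immediate from \eqref{K}. The third is the second one applied
to the pair $(\tau^{-1}Y,X)$. Now set
$$\Phi_\A(X_1,\dots,X_m)=\prod_kx_k^{s_{j_k}}\prod_k\prod_{A\in\A}K(A,X_k)\prod_{k<l}K(X_k,X_l).$$

\subsection{Cycles}
A \emph{cycle} $\Gamma$ of depth $d$ consists of letters $X_1^0,\dots,X_m^0$, of which $d_i$
have color in the orbit of $i$, and a holomorphic germ $\chi(y_1,\dots,y_m)$ at the origin.
Define
$$\int_\Gamma\Phi_\A F=\sum_{N\in\Z^m}\ \Res_{y_m=0}\cdots\Res_{y_1=0}
\chi(y)\,(\Phi_\A F)(X_1,\dots,X_m)\,dy,$$
where $X_k=\tau^{N_k}(j_k^0,x_k^0e^{y_k})$. Replacing some $X_k^0$ by $\tau X_k^0$ does not
change the sum.

\begin{lem}\label{conv}
Let $F\in\F(\A)$. The term with index $N$ vanishes unless each $p^{N_k}x_k^0$ lies in
$a\h^\Z p^{\Z_{\ge0}}$ for some Drinfeld root $a$. The sum converges absolutely when all
$|u_i|$ are small enough.
\end{lem}

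\begin{proof}
When the residue in $y_k$ is taken, the later variables are generic. So a pole at $y_k=0$
can only come from a factor involving $X_k$ and an earlier or frozen letter with coordinate
$x$. Such a factor is singular only for $x_k\in x\h^\Z p^{\Z_{\ge0}}$. This proves the first
claim by induction on $k$. In particular the $N_k$ are bounded below.

All the denominators have the form $1-cp^ne^{y_k-y_l}$ or $1-cp^ne^{\pm y_k}$, with $c$ in a
finite set and $n\in\Z$. The numbers $cp^n$ do not accumulate at $1$. Hence every iterated
residue is an integral over one fixed small torus $|y_k|=\varepsilon_k$,
$\varepsilon_1<\dots<\varepsilon_m$, on which the denominators are uniformly bounded away
from zero. On this torus $F$ and each factor $K$ are bounded by $C^{1+\sum|N_k|}$. Indeed,
the number of factors in \eqref{K} with $|p^n\xi|\ge1$ grows at most linearly in $N$, and
each of them is bounded. Finally, $\prod x_k^{s_{j_k}}$ contributes $\prod u_{j_k}^{N_k}$.
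\end{proof}

\begin{lem}\label{cyc}
Let $F\in\F(\A')$, and let $G\in\F(\tau\A'')$ have depth $\gamma$. For small $u$,
$$\int_\Gamma\Phi_{\A'\sqcup\tau\A''}\,(F*G)
=u^\gamma\int_\Gamma\Phi_{\A'\sqcup\A''}\,\big((G\circ\tau)*F\big).$$
\end{lem}

\begin{proof}
Consider the summand of $F*G$ given by a decomposition $P\sqcup Q$. Replace each letter
$Y\in Q$ by $\tau Y$, which only shifts the index $N$. Then all the letters of $G$, frozen or
not, have been moved by $\tau$. The powers $x^s$ give the factor $u^\gamma$. By \eqref{Keq},
the factors $K$ within $G$ do not change. For a letter $X$ of $F$ and a letter $Y$ of $G$,
the factor $K\cdot\zeta(X,\tau Y)$ becomes $K\cdot\zeta(Y,X)$, whichever of the two comes first.
For two frozen letters $K=\zeta=1$. We obtain $u^\gamma$ times the corresponding summand of
the right side.
\end{proof}

\subsection{The solutions}
Put $T_\Gamma(m)=\int_\Gamma\Phi_\A m$ for $m\in\M_d$. On each translate of $\WW$ put
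$$\Psi_\Gamma(\eta)=\int_\Gamma\Phi\,w(\eta),$$
where $\Phi$ is built from the roots of that translate and the cycle is the same for all.

\begin{thm}\label{t1}
The functions $T_\Gamma(m)$ and $\Psi_\Gamma(\eta)$ extend meromorphically to $s\in\C^I$ and
are holomorphic where $u$ is nonresonant. For every such $s$:
\begin{enumerate}
\item each $\Psi_\Gamma$ solves the qKZ equations \eqref{kz1}, \eqref{kz2};
\item the $\Psi_\Gamma$ span $\Sol_d$, and $\dim\Sol_d=\dim\WW_d$;
\item the $T_\Gamma$ span the space of traces, and $T\mapsto T\circ w$ is an isomorphism from
this space onto $\Sol_d$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Continuation.} By Lemma~\ref{cyc} with $\A''=\varnothing$, the integral kills any given
twisted commutator for small $u$. Let $E=\prod_kx_k$ and $\mathbf 1=(1,\dots,1)$.
Multiplication by $E$ is an invertible operator on $\M_d$, and
\begin{equation}\label{dyn}
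T_\Gamma(Em;s)=T_\Gamma(m;s+\mathbf 1).
\end{equation}
Apply Proposition~\ref{first} to $E^{-k}m$. For small $u$ this gives
$$T_\Gamma(m;s)=\Psi_\Gamma\big(\eta_k(p^ku);\,s+k\mathbf 1\big),$$
with $\eta_k$ rational and regular at nonresonant points. The integrals of a basis of weight
functions converge in a fixed polydisc in $u$. Since $|p|<1$, the right side provides the
continuation as $k$ grows. The trace relations and \eqref{dyn} persist. The same argument
applies to every translate.

\emph{The equations.} The function $\Phi$ does not depend on the order of the factors, so
\eqref{kz1} follows from $w(\check R\eta)=w(\eta)$. For \eqref{kz2} apply Lemma~\ref{cyc} to
$$F=w(\eta_n)*\dots*w(\eta_2),\qquad G=w_{\tau W_1}(\eta_1).$$
By Proposition~\ref{wprop}, $F*G$ and $(G\circ\tau)*F$ are the weight functions of the
arguments on the two sides of \eqref{kz2}. This proves (1).

\emph{Completeness.} Take letters $X_k^0$ of arbitrary colors with coordinates in
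$\bigcup_la_l\h^\Z$. By Lemma~\ref{conv} and \eqref{gen}, only the terms with all $N_k\ge0$
contribute. At $N=0$ the infinite products in \eqref{K} are holomorphic and nonzero. So for
any integers $n_k$ we can choose $\chi$ such that, near $X^0$,
$$\chi\Phi_\A=\frac{\prod_kx_k^{n_k}}{\prod_k\prod_{A\in\A}\zeta(A,X_k)\prod_{k<l}\zeta(X_k,X_l)}.$$
This $\chi$ cancels the factor $(x^0e^y)^s$. Therefore $T_\Gamma(m)$ is a convergent power series
in $u$ whose coefficients do not depend on $s$. Its constant term $T^0_\Gamma(m)$ is the
residue at $X^0$.

The trace relation shows that $T_\Gamma^0$ vanishes on $\M*\n^-U^-$. By \eqref{counit},
$T^0_\Gamma(w(Fv))=T^0_\Gamma(F*1)$ for $F\in U^-$. Now sum over $x^0$. By \eqref{psi} and
Lemma~\ref{res}, the span of the forms $T_\Gamma^0\circ w$ contains all the forms
$$\eta\mapsto\langle v^*,e_{j_1,n_1}\cdots e_{j_m,n_m}\eta\rangle .$$
These span $\WW_d^*$, because $\WW$ is simple. Choose finitely many $\Gamma$ for which the
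$T^0_\Gamma\circ w$ form a basis. Then the $\Psi_\Gamma$ form a basis of $\WW_d^*$ for all small $u$.

By \eqref{dyn}, the span of all the $T_\Gamma$ has the same dimension at $s$ and at
$s+k\mathbf 1$. So this dimension is at least $\dim\WW_d$ whenever $u$ is nonresonant. By
Proposition~\ref{first}, the map $T\mapsto T\circ w$ embeds the space of traces into $\WW_d^*$.
This proves (2) and (3).
\end{proof}

\begin{rem}
Let $\sigma=\mathrm{id}$. Let the $a_l$ vary, keeping $\chi$ fixed and moving each $x_k^0$
proportionally to the $a_l$ in whose coset it lies. The substitution $a_l\mapsto pa_l$ only
reindexes the sum. So the $\Psi_\Gamma$ give a fundamental system of multivalued analytic
solutions of the qKZ equations. Every other solution is a combination of them with
$p$--periodic coefficients. This applies in particular to the correlators of intertwining
operators of \cite{IFR}, after the usual scalar normalization.\qed
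\end{rem}

\section{Reduction of conformal blocks}

\subsection{Screened blocks}
The Dynkin diagram is a tree, so there are integers $c_i$, $i\in I$, with
$c_i-c_j=\rho_{ij}$ whenever $i<j$ are adjacent. For a Drinfeld root $A$ let $(i',a)$ be the
first of $A,\tau A,\tau^2A,\dots$ whose color lies in $I'$. Put
$$V_A=V_i\big(p^{(c_i-\rho_i)/2}a\big),\qquad \mathbf V=\ :\!\prod_{A\in\A}V_A\!:\,.$$
Up to a scalar factor, $\mathbf V$ is the product of $n$ vertex operators, one fused from the
roots of each $W_l$.

Take a sequence $i_1,\dots,i_m$ in which each $i\in I$ occurs $d_i$ times, points
$z_k^0\in\C^\times$, and a holomorphic germ $\chi$. The corresponding \emph{screened block} is
\begin{equation}\label{block}
\sum_{N\in\Z^m}\ \Res_{y_m=0}\cdots\Res_{y_1=0}\chi(y)\,
S_{i_m}(z_m)\cdots S_{i_1}(z_1)\,\mathbf V\,dy,
\end{equation}
where $z_k=z_k^0\,p^{\rho_{i_k}N_k}e^{y_k}$. Thus each screening current is summed over a
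lattice with its own step. The block is an operator from $\pi_\nu$ to the completion of
$\pi_{\nu'}$, where $\nu'$ is determined by $\nu$, $\A$ and $d$. Its matrix elements are defined by
analytic continuation in $\nu$, which Lemma~\ref{corr} and Theorem~\ref{t1} provide. Let
$\mathcal B_d$ be the span of all the screened blocks.

Put $\nu_i=(\nu,\alpha_i)/\beta$ in case $(-)$ and $\nu_i=-(\nu,\alpha_i)/r_i$ in case $(+)$.
We relate $\nu$ to the twist by
\begin{equation}\label{snu}
s_i=\nu_i+b_{ii}-\sum_{j\in I}d_jb_{ij}-\sum_{(j',a)\in\A}b_{ij'} .
\end{equation}

\subsection{The correlators}

\begin{lem}\label{corr}
Put $z_k=p^{c_{i_k}/2}x_k$ and $X_k=(i_k,x_k)$. For $\lambda\in\pi_\nu$ and $\lambda'$ in the
graded dual of $\pi_{\nu'}$,
$$\langle\lambda',S_{i_m}(z_m)\cdots S_{i_1}(z_1)\mathbf V\lambda\rangle
=c\,\big(\Phi_\A\,\Omega\,h_{\lambda',\lambda}\big)(X_1,\dots,X_m).$$
The constant $c\neq0$ does not depend on $\lambda,\lambda'$. The polynomials
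$h_{\lambda',\lambda}\in\Lambda_d$ do not depend on the order of the currents, and they span
$\Lambda_d$. For the highest vectors $h_{\lambda',\lambda}=1$.
\end{lem}

\begin{proof}
Let $h_{\lambda',\lambda}$ be the matrix element of the normally ordered product of the
oscillator parts. This operator is an exponential. In it the mode $a_i[-n]$ is multiplied
by a nonzero multiple of the $n$th power sum of the variables of color $i$, plus a
constant. The Heisenberg pairing is nondegenerate. So by induction on the degree the matrix
elements span all polynomials in these power sums, that is, $\Lambda_d$.

It remains to compare the contractions with $\Phi_\A\Omega$. Let $k<l$, and write
$\xi=x_k/x_l$, $B=B_{i_ki_l}$, $\tilde p=p_{i_ki_l}$. By \eqref{fold}, \eqref{Omega} and
\eqref{K}, this pair contributes to $\Phi_\A\Omega$ a constant times $\xi^{b_{i_ki_l}}$ times
$$(1-\xi)\frac{(\tilde p\h^{B}\xi;\tilde p)}{(\h^{-B}\xi;\tilde p)},\qquad
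\frac{(\tilde p\h^{B}\xi;\tilde p)}{(\tilde p\h^{-B}\xi;\tilde p)},\qquad
\frac{(\h^{B}\xi;\tilde p)}{(\h^{-B}\xi;\tilde p)}$$
for $i_k=i_l$, $i_k<i_l$ and $i_k>i_l$ respectively. The first expression is \eqref{ope1}.
For adjacent nodes, $\tilde p^{1/2}z_k/z_l$ equals $\tilde p\,\xi$ if $i_k<i_l$ and $\xi$ if
$i_k>i_l$. So the other two expressions are \eqref{ope2}.

Let $A$ be a root and $(i',a)$ the translate used to define $V_A$. Together with a letter
$(i,x)$ it contributes the third expression, with $\xi=a/x$, $B=B_{ii'}$ and
$\tilde p=p^{\rho_i}$. This is the contraction of $S_i$ with $V_A$. Letters of the other colors
in $I$ contribute nothing on either side.

Finally we compare the powers of $x_l$. Count the frozen letters as preceding all the
others. The exponent is $s_{i_l}+\sum_{k>l}b_{i_li_k}-\sum_{k<l}b_{i_li_k}$ in $\Phi_\A$, and
$\nu_{i_l}-2\sum_{k<l}b_{i_li_k}$ in the correlator. The two agree by \eqref{snu}.
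\end{proof}

\subsection{The correspondence}
Let $u$ be nonresonant and $\Psi\in\Sol_d$. By Theorem~\ref{t1}, $\Psi=T\circ w$ for a unique
trace $T$. We define the \emph{Drinfeld--Sokolov reduction} of $\Psi$ as the operator with
matrix elements
$$\langle\lambda',\DS(\Psi)\lambda\rangle=T(\Omega\,h_{\lambda',\lambda}).$$

\begin{thm}\label{t2}
Let $\g$ be any simple Lie algebra and choose either family of screening currents. Let
$W_1,\dots,W_n$ be simple finite-dimensional $U_\h(L\fa)$--modules satisfying \eqref{gen},
and let $u$ be nonresonant.
\begin{enumerate}
\item The map $\DS$ is an isomorphism $\Sol_d\to\mathcal B_d$. It sends each $\Psi_\Gamma$ to a
nonzero constant times the screened block with the same cycle. In particular
$\dim\mathcal B_d=\dim\WW_d$.
\item Each matrix element of $\DS(\Psi)$ is the value of $\Psi$ on a vector of $\WW_d$ that is
rational in $u$. Conversely, each component of $\Psi$ is a finite linear combination of
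matrix elements of $\DS(\Psi)$, with coefficients independent of $\Psi$.
\item The vacuum matrix element of $\DS(\Psi)$ is $\Psi(\theta)$. The vector
$\theta\in\WW_d$ is rational in $u$ and does not depend on $a_1,\dots,a_n$ or on $p$.
\end{enumerate}
\end{thm}

\begin{proof}
Applying powers of $\tau$, we may assume that the base letters of a cycle $\Gamma$ have colors
$i_k\in I$. The function $\Omega$ vanishes unless all the colors lie in $I$. So in
$T_\Gamma(\Omega h)$ only the terms with $\rho_{i_k}\mid N_k$ for all $k$ survive. By
Lemma~\ref{corr}, $\DS(\Psi_\Gamma)$ is a nonzero constant times the block \eqref{block} with
$z_k^0=p^{c_{i_k}/2}x_k^0$ and the same $\chi$. Every screened block arises in this way, and the
$\Psi_\Gamma$ span $\Sol_d$. Hence the image of $\DS$ is $\mathcal B_d$.

If $\DS(\Psi)=0$, then $T$ vanishes on $\Omega\Lambda_d$, because the $h_{\lambda',\lambda}$ span
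$\Lambda_d$. By Proposition~\ref{second}, $T=0$. This proves (1).

The first claim of (2) is Proposition~\ref{first} for $m=\Omega h_{\lambda',\lambda}$. By (1), the
matrix elements separate the points of the finite-dimensional space $\Sol_d$. So they span
its dual, which is the second claim. Statement (3) is the last assertion of
Proposition~\ref{first}, since $\Omega$ is a multiple of $[\jj_0,1]$.
\end{proof}

\begin{rem}
Up to a constant, $\theta$ is the class of
$f_1^{d_1}\cdots f_\ell^{d_\ell}\cdot(1\ot v)$ modulo twisted commutators, where
$I=\{1<\dots<\ell\}$. These ordered monomials are the terms of a quantum analogue of
$\exp(f_1)\cdots\exp(f_\ell)$. That product lies in the Bruhat cell of the Coxeter element,
the cell that defines the constraint in \cite{FRS,SS}.

For example, let $\fa=\mathfrak{sl}_2$ and $d=1$, and let $\WW$ have $k$ roots. Then
$f\cdot(1\ot v)=\h^{-k}f\ot v+1\ot fv$, while $f\ot v$ is congruent to $uf\cdot(1\ot v)$. Hence
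$\theta=fv/(1-u\h^{-k})$.\qed
\end{rem}

\begin{rem}
In case $(+)$ the blocks are counted by modules of $\fa$, and not by modules of the
untwisted quantum affine algebra of ${}^L\g$. Take $\g=B_2$, so that $\fa=\mathfrak{sl}_4$,
and take $\WW=\Lambda^2\C^4$ and $d=(1,1)$. Theorem~\ref{t2} gives $\dim\mathcal B_d=2$. The
corresponding weight space of the five-dimensional module of ${}^L\g$ is a line. This
agrees with the expectation of \cite{FHR} that the spaces of states for this family have
the size of modules over the twisted affine algebra Langlands dual to $\widehat\g$.\qed
\end{rem}

\begin{thebibliography}{99}

\bibitem{AFO} Aganagic, M., Frenkel, E., Okounkov, A., Quantum $q$--Langlands
correspondence, {\em Trans. Moscow Math. Soc.} {\bf 79} (2018), 1--83.

\bibitem{AO} Aganagic, M., Okounkov, A., Quasimap counts and Bethe eigenfunctions,
{\em Mosc. Math. J.} {\bf 17} (2017), 565--600.

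\bibitem{Be} Beck, J., Braid group action and quantum affine algebras,
{\em Comm. Math. Phys.} {\bf 165} (1994), 555--568.

\bibitem{CP} Chari, V., Pressley, A., A guide to quantum groups, Cambridge University
Press, 1994.

\bibitem{Da} Damiani, I., La $R$--matrice pour les alg\`ebres quantiques de type affine
non tordu, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 31} (1998), 493--523.

\bibitem{DS} Drinfeld, V.G., Sokolov, V.V., Lie algebras and equations of Korteweg--de
Vries type, {\em J. Sov. Math.} {\bf 30} (1985), 1975--2035.

\bibitem{En} Enriquez, B., On correlation functions of Drinfeld currents and shuffle
algebras, {\em Transform. Groups} {\bf 5} (2000), 111--120.

\bibitem{EKP} Enriquez, B., Khoroshkin, S., Pakuliak, S., Weight functions and Drinfeld
currents, {\em Comm. Math. Phys.} {\bf 276} (2007), 691--725.

\bibitem{FF} Feigin, B., Frenkel, E., Quantization of the Drinfeld--Sokolov reduction,
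{\em Phys. Lett.} {\bf B246} (1990), 75--81.

\bibitem{FJMM} Feigin, B., Jimbo, M., Miwa, T., Mukhin, E., Quantum toroidal
$\mathfrak{gl}_1$ and Bethe ansatz, {\em J. Phys.} {\bf A48} (2015), 244001.

\bibitem{FL} Francone, L., Leclerc, B., An introduction to $(G,c)$--bands, Preprint (2025).

\bibitem{FHR} Frenkel, E., Hernandez, D., Reshetikhin, N., Folded quantum integrable
models and deformed $\mathcal W$--algebras, {\em Lett. Math. Phys.} {\bf 112} (2022).

\bibitem{FKSZ} Frenkel, E., Koroteev, P., Sage, D.S., Zeitlin, A.M., $q$--Opers,
$QQ$--systems, and Bethe Ansatz, arXiv:2002.07344.

\bibitem{FM} Frenkel, E., Mukhin, E., Combinatorics of $q$--characters of
finite-dimensional representations of quantum affine algebras, math/9911112.

\bibitem{FR} Frenkel, E., Reshetikhin, N., Deformations of $\mathcal W$--algebras
associated to simple Lie algebras, q-alg/9708006.

\bibitem{FRS} Frenkel, E., Reshetikhin, N., Semenov-Tian-Shansky, M.A., Drinfeld--Sokolov
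reduction for difference operators and deformations of $\mathcal W$--algebras I. The case
of Virasoro algebra, q-alg/9704011.

\bibitem{IFR} Frenkel, I.B., Reshetikhin, N., Quantum affine algebras and holonomic
difference equations, {\em Comm. Math. Phys.} {\bf 146} (1992), 1--60.

\bibitem{He} Hernandez, D., Simple tensor products, {\em Invent. Math.} {\bf 181} (2010),
649--675.

\bibitem{Ma} Matsuo, A., Quantum algebra structure of certain Jackson integrals,
{\em Comm. Math. Phys.} {\bf 157} (1993), 479--498.

\bibitem{Ne} Negu\c t, A., Category $\mathcal O$ for quantum loop algebras, Preprint (2025).

\bibitem{NT} Negu\c t, A., Tsymbaliuk, A., Quantum loop groups and shuffle algebras via
Lyndon words, {\em Adv. Math.} {\bf 439} (2024).

\bibitem{Re} Reshetikhin, N., Jackson-type integrals, Bethe vectors, and solutions to a
difference analog of the Knizhnik--Zamolodchikov system, {\em Lett. Math. Phys.} {\bf 26}
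(1992), 153--165.

\bibitem{SV} Schechtman, V., Varchenko, A., Arrangements of hyperplanes and Lie algebra
homology, {\em Invent. Math.} {\bf 106} (1991), 139--194.

\bibitem{SS} Semenov-Tian-Shansky, M.A., Sevostyanov, A.V., Drinfeld--Sokolov reduction
for difference operators and deformations of $\mathcal W$--algebras II. General semisimple
case, q-alg/9702016.

\bibitem{Se} Sevostyanov, A., Drinfeld--Sokolov reduction for quantum groups and
deformations of $\mathcal W$--algebras, math/0107215.

\bibitem{TV1} Tarasov, V., Varchenko, A., Jackson integral representations for solutions
of the quantized Knizhnik--Zamolodchikov equation, {\em St. Petersburg Math. J.} {\bf 6}
(1995), 275--313.

\bibitem{TV2} Tarasov, V., Varchenko, A., Geometry of $q$--hypergeometric functions,
quantum affine algebras and elliptic quantum groups, {\em Ast\'erisque} {\bf 246} (1997).

\bibitem{Z1} Zeitlin, A.M., The $q$--Miura transformation and fundamental
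$q$--characters, arXiv:2611.40362.

\bibitem{Z2} Zeitlin, A.M., Differential monodromy, $q$--opers, and universal
$(G,q)$--Wronskians, arXiv:2611.13446.

\end{thebibliography}

\end{document}
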